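\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\def\e{\varepsilon}
\def\E{\mathbb{E}}
\def\cost{\mathrm{cost}}
\def\sd{\mathbin{\triangle}}
\newcommand{\fl}[1]{\langle #1\rangle}
\title{\bf Counting tetrahedra: triple systems and projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the minimum density of tetrahedra in a $3$-uniform hypergraph of given edge density, for an infinite sequence of edge densities tending to $1$. The optimal constructions consist of a projective plane with an iterated affine plane inside each point. This is a hypergraph counterpart of Goodman's theorem on triangles, and it improves a bound of de Caen from 1983.

More precisely, we give rational functions $q(k)$ and $\tau(k)$ such that, for every large real $k$, edge density $1-q(k)$ forces tetrahedron density at least $\tau(k)$. The bound is attained if and only if $k$ is the order of a finite projective plane.
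\end{abstract}

\section{Introduction}

Rademacher, Erd\H os \cite{E} and Lov\'asz and Simonovits \cite{LS} found the least number of triangles in a graph with slightly more than $n^2/4$ edges. Mubayi \cite{M1} proved such a result for every color critical graph (see also \cite{PY}), and then for several hypergraphs whose Tur\'an numbers are known \cite{M2,M3}. For cliques in graphs, the asymptotic answer is known at every edge density. Goodman's bound for triangles \cite{G} is sharp at the densities $1-1/k$, and the problem was completed by Razborov \cite{R1}, Nikiforov \cite{N} and Reiher \cite{Re}.

Here we study the first complete hypergraph, the tetrahedron $K_4^3$. The method of \cite{M1,M2} starts from a Tur\'an theorem and its stability version, and neither is available: Tur\'an's conjecture that the threshold density is $5/9$ is open (see \cite{R2,J} for upper bounds). Nevertheless, the counting problem can be solved exactly at infinitely many densities.

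\begin{definition}
Let $F(p)$ be the smallest limit of the tetrahedron densities in a sequence of $3$-graphs whose orders tend to infinity and whose edge densities tend to $p$.
\end{definition}

The closest earlier result is de Caen's inequality \cite{C}, which gives $F(p)\ge p(3p-2)$. As far as we know, no value of $F$ strictly between $0$ and $1$ had been determined. For real $k>1$ put $r=k+1$, $v=k^2+k+1$, and
\begin{gather*}
A(r)=\frac{k}{(k+1)(k^2+1)},\qquad
B(r)=\frac{(k-1)(k^4-k^3+k^2-k+1)}{(k+1)(k^6-1)},\\
q(k)=\frac1r-\frac{k^2+A(r)}{v^2},\\
\tau(k)=1-4q(k)+\frac3{v^3}\left(\frac{k(k^4+k^3+3k^2+k+3)}{k+1}+B(r)\right).
\end{gather*}

\begin{theorem}\label{main}
There is a constant $k_0$ such that, for every real $k\ge k_0$,
$$F(1-q(k))\ge\tau(k).$$
Equality holds if and only if $k$ is an integer and there is a projective plane of order $k$.
\end{theorem}

The examples attaining the bound are as follows. Take a projective plane of order $k$ and an affine plane of order $k$. For each projective point $P$, match the $k+1$ lines through $P$ with the $k+1$ parallel classes of the affine plane. The vertices are the sequences $(P,a_1,\ldots,a_m)$, where the $a_i$ are affine points and $m\to\infty$. We color pairs of vertices with projective lines. Two vertices with different first entries receive the line joining these entries. Two vertices with the same first entry $P$, which first differ in $a_i\ne a_i'$, receive the line through $P$ matched with the direction of $a_ia_i'$. The edges of the $3$-graph are the triples that are not monochromatic. We compute its densities after Lemma \ref{expand}.

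Let us record two consequences.

{\bf Special densities.} Theorem \ref{main} determines $F(1-q(k))$ for every large prime power $k$. By the Bruck--Ryser theorem \cite{BR}, the inequality is strict for infinitely many other integers. A complete determination of $F$ near $1$ would decide which large integers are orders of projective planes.

{\bf All high densities.} Since $q(k)=k^{-1}-2k^{-2}+O(k^{-3})$, we may regard $\tau$ as an analytic function of $q$ near $0$. Expanding gives
\begin{equation}\label{series}
\tau=1-4q+3q^2+3q^3+O(q^4).
\end{equation}
De Caen's bound is $1-4q+3q^2$, so we improve it at every density close to $1$. It also follows that $F(1-q)=1-4q+(3+o(1))q^2$ as $q\to0$. Indeed, if $j$ is the number of missing triples in a random $4$-set, then the tetrahedron density is
\begin{equation}\label{jcount}
1-4q+\E(j-1)_+,
\end{equation}
and adding edges cannot increase the last term. So it suffices to add edges to the construction for a prime $k$ with $q\le q(k)=(1+o(1))q$. Our theorem says nothing about densities near $5/9$, and we make no attempt to estimate $k_0$.

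To prove the theorem we show that the missing triples lie mostly inside sets that behave like lines. A quantitative form of the classical second moment proof of Fisher's inequality then produces points. Inside each point there remains a coloring problem, which reproduces itself at a smaller scale. It is a perturbation of the many color version of the Erd\H os--S\'os rainbow triangle problem. For three colors that problem was solved in \cite{B}, and the optimum is the iterated affine plane of order $2$. Our proof of Theorem \ref{main} does not rely on any of the cited results.

Throughout, we fix constants $\zeta\ll\beta\ll\delta\ll1$, each sufficiently small in terms of those to its right, and $\e>0$ is sufficiently small in terms of all three. The constants implicit in $O(\cdot)$, $\lesssim$ and $\gtrsim$ do not depend on $\e,\zeta,\beta,\delta$. We work in a finite probability space $V$ whose elements have positive mass. For $X\subseteq V^i$, the symbol $|X|$ denotes its product measure, and $\E$ is the average over $V$. Tuples are ordered and may have repeated entries.

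\section{Three lemmas}

A \emph{graph} $G$ on $\ell\subseteq V$ is a symmetric subset of $\ell^2$, and $d(x)$ is the measure of the neighborhood of $x$. Let $T(G)$ be the measure of the triangles. Let $C(G)=\int d^2-T(G)$ be the measure of the \emph{cherries}, the triples $(x,y,z)$ with $xy,xz\in G$ and $yz\notin G$. Let $Q(G)$ be twice the measure of the homomorphisms from $K_4$ minus an edge, less the measure of those from $K_4$. Equivalently, $3Q(G)=\int_{\ell^4}(j-1)_+$, where $j$ counts the triangles among the four triples of a quadruple. In particular $Q\ge0$.

Suppose that $|\ell|=L$ and that $M=\ell^2\setminus G$ has measure $e$ and degree function $d_M$. Inclusion-exclusion gives
\begin{equation}\label{ie}
\begin{aligned}
T(G)&=L^3-3Le+3\textstyle\int d_M^2-T(M),\\
C(G)&=Le-2\textstyle\int d_M^2+T(M),\\
Q(G)&=L^4-4L^2e+4L\textstyle\int d_M^2+e^2+R_4(M),
\end{aligned}
\end{equation}
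where $R_4$ is a fixed linear combination of homomorphism measures of connected graphs on four vertices. Hence, if $|L-\e|\le\delta\e$ and $d_M\le\delta\e$, adding pairs of measure $a$ to $G$ changes $T$, $C$ and $Q$ by
\begin{equation}\label{add}
(3+O(\delta))\e a,\qquad -(1+O(\delta))\e a,\qquad (4+O(\delta))\e^2a.
\end{equation}

Given $r=k+1$, we use two sets of parameters:
$$\text{affine: } w_*=1/k^2,\ L_*=1/k;\qquad \text{projective: } w_*=1/v,\ L_*=r/v.$$
In both cases put $g_*=w_*/r$, $f_*=w_*-g_*$ and $h_*=kw_*$. Then $L_*-f_*=1/r$, $rf_*=h_*$ and $rL_*=1+h_*$. Define
$$\chi=L^3-w^3-4(L^2-w^2)f+(4L-5w)f^2+L(2f_*f-f_*^2).$$
A star on a function denotes its value at the starred parameters.

\begin{lemma}\label{expand}
Let $G$ be a graph on a set $\ell$ of measure $L$, and fix disjoint subsets $P$ of $\ell$. For $x\in P$, let $w=|P|$ and let $f$ be the measure of the non-neighbors of $x$ in $P$. For other $x\in\ell$ let $w=f=0$. Put $s=L-d(x)-f$. Then
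\begin{align*}
C(G)&=\int_\ell\big[(L-w)f+Ls+O(s(s+f))\big]+\sum_PC(G[P]),\\
Q(G)&\ge\int_\ell\big[\chi-4L^2s-O(Ls(s+f))\big]+\sum_PQ(G[P]).
\end{align*}
If $s\equiv0$, the two sides of the inequality differ by $O(\int_\ell(f-f_*)^2)$.
\end{lemma}

\begin{proof}
First let $s\equiv0$. Then $M$ is the disjoint union of the $M[P]$, so $T(M)$ and $R_4(M)$ are sums over $P$. Apply (\ref{ie}) to $G$ and to each $G[P]$. This gives the formula for $C$ and, with $e_P=\int_Pf$,
$$Q(G)-\sum_PQ(G[P])=\int_\ell\big[L^3-w^3-4(L^2-w^2)f+4(L-w)f^2\big]+e^2-\sum_Pe_P^2.$$
Now use $e^2\ge2Lf_*e-L^2f_*^2$ and $e_P^2\le|P|\int_Pf^2$. The loss in these inequalities is $O(\int(f-f_*)^2)$.

In general, compare $G$ with the graph obtained by adding the pairs counted by $s$. These pairs contribute $\int s$ to $e$. They contribute $O(\int s(s+f))$ to $\int d_M^2$ and $T(M)$, and $O(L\int s(s+f))$ to $R_4(M)$. Their contribution to $e^2$ is nonnegative.
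\end{proof}

Substitution shows that, with the affine parameters,
\begin{equation}\label{aff}
A(r)=r(L_*-w_*)f_*+A(r)w_*^2,\qquad B(r)=r\chi_*+B(r)w_*^3,
\end{equation}
and, with the projective parameters,
\begin{equation}\label{proj}
\begin{aligned}
q(k)&=1/r-r(L_*-w_*)f_*-A(r)w_*^2,\\
\tau(k)&=1-4q(k)+3\big(r\chi_*+B(r)w_*^3\big).
\end{aligned}
\end{equation}
This verifies the construction. Color the pairs of sequences $(a_1,\ldots,a_m)$ by direction, as in the introduction, and color loops arbitrarily. All color degrees tend uniformly to $1/r$. Apply Lemma \ref{expand} to each affine line, with the sets $P$ given by $a_1$. Here $s\equiv0$ and $f\to f_*$, so by (\ref{aff}) the sums of $C$ and $Q$ over the colors tend to $A(r)$ and $B(r)$. Now apply the lemma to the projective lines. Two monochromatic triples in a $4$-set have the same color, so the last term of (\ref{jcount}) is $3\sum Q+o(1)$. By (\ref{proj}), the densities of missing triples and of tetrahedra tend to $q(k)$ and $\tau(k)$.

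\medskip
A \emph{line system} is a family of sets $\ell\subseteq V$, called lines, with graphs $G_\ell$ on $\ell$ that partition $\bigcup\ell^2$. We require that $\big||\ell|-\e\big|\le\delta\e$ and that $\ell^2\setminus G_\ell$ has maximum degree at most $\delta\e$.

Fix a line system, a real $r=k+1$ with $|r\e-1|\le\delta$, and one of the two sets of parameters. In the affine case, assume also that $r$ is an integer and that the lines split into $r$ classes, each consisting of pairwise disjoint lines. Let $r(x)$ count the lines through $x$, and let $m(x,y)$ count those through both $x$ and $y$. Put
$$u(x)=|\{y:m(x,y)=0\}|,\qquad h(x)=\int(m(x,y)-1)_+\,dy,$$
and let $\gamma=\E u(x)$ and $h=\E h(x)$.

Call $x$ \emph{thin} if $r(x)<r/2$. Otherwise the \emph{point} of $x$ is the set of vertices lying on exactly the same lines as $x$. For each incident pair $(x,\ell)$, define $L,w,f,s$ as in Lemma \ref{expand}, using $G_\ell$ and the points, and put $g=w-f$. Note that $w=w(x)$ depends only on $x$. With $\bar s(x)=\sum_{\ell\ni x}s$, we have
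\begin{equation}\label{sums}
\sum_{\ell\ni x}g=w(x),\qquad \sum_{\ell\ni x}f=(r(x)-1)w(x)=h(x)-\bar s(x).
\end{equation}
Write $\fl{\cdot}=\sum_\ell\int_\ell(\cdot)$. Dots denote deviations, so $\dot L=L-L_*$, similarly for $w,f,g$, and $\dot r=r(x)-r$. Finally, let
$$S=\fl{\dot L^2}/\e,\qquad \Theta=|h-h_*|+S+\zeta(\gamma+\e|\E\dot r|).$$

\begin{lemma}\label{fisher}
The following hold.
\begin{enumerate}
\item[(i)] $\e^2\E\dot r^2\lesssim\Theta/\zeta$, and each of $\e^{-2}\E\dot w^2$, $|\E\dot w|$, $\e\fl{s}$ and $\e^{-1}\fl{s(s+f)}$ is $O(\sqrt\delta\,\Theta)$.
\item[(ii)] Suppose that $\pi'=O(1)$ on $[\e/2,2\e]$ and $\e/3\le\pi(L_*)\le2\e$. For constants $a_1,a_3=O(\e^{3/2})$ and $a_2=\pi(L_*)+O(\e^2)$,
$$\fl{a_1\dot L+a_2\dot f+a_3\dot g+\pi(L)s}\ge\tfrac13\e|h-h_*|-O(\delta^{1/4}\e\Theta).$$
\item[(iii)] In the projective case, if $\E\dot r=0$ and $\Theta=O(\e^5)$, then $S\lesssim|h-h_*|+\zeta\gamma$.
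\end{enumerate}
\end{lemma}

\begin{proof}
The definition of a line system gives $r(x)\le2r$ and $h(x)\le\delta\e r(x)$. It also gives $|\ell\cap\ell'|\le2\delta\e$ for distinct lines, since each pair in $\ell\cap\ell'$ is missing from $G_\ell$ or $G_{\ell'}$. Thin vertices have $u(x)\ge1/3$. Put $D(x)=h(x)-h_*$ and $\Lambda(x)=\sum_{\ell\ni x}\dot L$. Since $\sum_{\ell\ni x}L=1+h(x)-u(x)$, we have
\begin{equation}\label{row}
L_*\dot r=D-u-\Lambda,\qquad \fl{\dot L}=\E\Lambda=O(\Theta/\zeta),\qquad \E\Lambda^2\lesssim S.
\end{equation}

Let $\Pi$ be the set of ordered pairs of distinct lines, taken from different classes in the affine case. For such a pair write $i=|\ell\cap\ell'|$. Define
\begin{gather*}
I=\sum_\Pi(i-w_*)^2,\qquad I(x)=\sum_{\ell\ne\ell'\ni x}\frac{(i-w_*)^2}{i},\\
Y(x)=\int(m(x,y)-1)_+\,(r(x)-m(x,y))\,dy,\\
\sigma(x)=L_*(I(x)+Y(x))+u(x)h(x),\qquad \sigma=L_*(I+\E Y)+\E[u(x)h(x)].
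\end{gather*}
These are nonnegative, and $\E\sigma(x)\le\sigma$. Double counting gives
\begin{equation}\label{double}
\sum_{\ell\ne\ell'\ni x}i=r(x)h(x)-Y(x).
\end{equation}
If $r(x)\ge1$, then $r(x)(D-w_*\dot r)=Y(x)+\sum_{\ell\ne\ell'\ni x}(i-w_*)$. By Cauchy--Schwarz and (\ref{double}),
\begin{equation}\label{local}
(D-w_*\dot r)^2\le\frac{2h(x)(I(x)+Y(x))}{r(x)}\lesssim\delta\sigma(x).
\end{equation}
The middle term is $O(h(x)\sigma(x))$ if $x$ is not thin, and $h(x)\le3\sigma(x)$ if $x$ is thin. Thus, for every $x$,
\begin{equation}\label{hx}
h(x)\lesssim\e+\sigma(x).
\end{equation}
When $r(x)=0$ we have $|D|\le w_*|\dot r|$. So $\E D^2\lesssim\delta\sigma+\e^4\E\dot r^2$. Also $\e^2\E\dot r^2\lesssim\E D^2+\gamma+S$ by (\ref{row}). Consequently
\begin{equation}\label{D2}
\E D^2\lesssim\delta\sigma+\e^2\Theta/\zeta.
\end{equation}

The number of lines is $b=\fl{1/L}=O(\e^{-2})$. Expanding $1/L$ about $L_*$ gives $b=r/L_*+O(\e^{-2}\Theta/\zeta)$. The number of pairs in $\Pi$ is $b(b-1)$ in the projective case and at most $b^2k/r$ in the affine case. Both expressions equal $rk/w_*$ when $b=r/L_*$. Now $\sum_\Pi i=\E[r(x)(r(x)-1)]\ge rk-2r|\E\dot r|$, and $\sum_\Pi i^2$ is the average of (\ref{double}). Expanding $I$ therefore gives
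$$I+\E Y\le r(h-h_*)+\E[\dot rD]+O(\Theta/\zeta).$$
Multiply by $L_*$ and use (\ref{row}) to obtain
$$\sigma\le rL_*(h-h_*)+\E D^2-\E[D\Lambda]+O(\e\Theta/\zeta).$$
By (\ref{row}) and (\ref{D2}), the last three terms are $O(\sqrt\delta(\sigma+\Theta))$. Since $\sigma\ge0$, we conclude that
\begin{equation}\label{key}
\sigma\lesssim|h-h_*|+\sqrt\delta\,\Theta,\qquad h-h_*\ge|h-h_*|-O(\sqrt\delta\,\Theta).
\end{equation}
In particular $\e^2\E\dot r^2\lesssim\Theta/\zeta$.

Say that $y$ is \emph{close} to $x$ if $x$ is not thin and $m(x,y)>r(x)/2$. The vertices close to $x$ have measure $O(\e h(x))=O(\delta\e)$. The others contribute $O(\sigma(x))$ to $h(x)$. Let $\nu(x)$ be the measure of the vertices close to $x$ but outside its point. Splitting $s$ into its close and non-close parts, and using (\ref{hx}), we get
\begin{equation}\label{stray}
\bar s(x)\lesssim\sigma(x)+\nu(x)/\e,\qquad
\sum_{\ell\ni x}s(s+f)\lesssim\delta\e\sigma(x)+\e\nu(x).
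\end{equation}

We show that $\E\nu\lesssim\sqrt\delta\,\Theta$. A pair $x,y$ counted by $\E\nu$ has $m(x,y)>r/4$. If at least $\delta^{-1/2}$ lines contain exactly one of $x,y$, then the integrand of $Y(x)$ or $Y(y)$ at this pair is $\gtrsim r/\sqrt\delta$. Such pairs have measure $O(\sqrt\delta\,\sigma)$.

Otherwise, name the pair so that some line $\ell$ contains $x$ and not $y$. The lines containing $y$ and not $x$ cover at most $2\sqrt\delta\,\e$ of $\ell$. Every other $z\in\ell$ has $m(x,z)>m(y,z)$, so $m(y,z)=0$ or $m(x,z)\ge2$. The latter holds on a set of measure $O(\sigma(x)+\delta\e)$. Hence $u(y)+\sigma(x)\gtrsim\e$, and one end of the pair lies in a fixed set of measure $O((\gamma+\sigma)/\e)$. By (\ref{hx}), the partners of any vertex $z$ in such pairs have measure $O(\e^2+\e\sigma(z))$. So these pairs have measure $O(\e(\gamma+\sigma))$, which proves the bound on $\E\nu$.

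The estimates for $s$ in (i) now follow from (\ref{stray}). If $x$ is not thin, (\ref{sums}) gives $(r(x)-1)\dot w=D-w_*\dot r-\bar s$. By (\ref{local}) and (\ref{hx}), this implies $\dot w^2\lesssim\e^2(\delta\sigma(x)+\e\bar s)$. If $x$ is thin, then $\dot w^2\lesssim\e^4u(x)$. This bounds $\E\dot w^2$. Averaging (\ref{sums}) gives
$$k\,\E\dot w=h-h_*-\fl{s}-w_*\E\dot r-\E[\dot r\dot w],$$
and Cauchy--Schwarz completes the proof of (i).

For (ii), note that $\fl{\dot f}=h-h_*-\fl s-f_*\E\dot r$ and $\fl{\dot g}=\E\dot w-g_*\E\dot r$. Thus the left side equals
$$\pi(L_*)(h-h_*)+O\big(\e^{3/2}\Theta/\zeta+\e^2\fl s+\fl{|\dot L|s}\big).$$
Apply (i), Cauchy--Schwarz and (\ref{key}).

For (iii), we have $\Lambda(x)^2\le r(x)\sum_\ell\dot L^2=O(\e^4)$. Put $Z=D-w_*\dot r-u$, so that $Z=\Lambda+(L_*-w_*)\dot r$. Since $r(x)-r(y)$ is an integer, $|\Lambda(x)-\Lambda(y)|\le|Z(x)-Z(y)|$. By (\ref{local}) and (\ref{hx}),
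$$\mathrm{Var}\,\Lambda\lesssim\E\min(Z^2,\e^4)\lesssim\e\sigma+\e^2\gamma.$$
Also $(\E\Lambda)^2\lesssim\e^2(|h-h_*|+\gamma)$. On the other hand, $I\lesssim\Theta/\e=O(\e^4)$, so
$$\E\Lambda^2=\sum_{\ell,\ell'}|\ell\cap\ell'|\,\dot L_\ell\dot L_{\ell'}\ge\sum_\ell(L-w_*-\sqrt I)\dot L^2\gtrsim\e S.$$
By (\ref{key}), $S\lesssim|h-h_*|+\sqrt\delta\,\Theta$, and (iii) follows.
\end{proof}

The last lemma solves the problem that arises inside a point.

\begin{lemma}\label{color}
Let $r$ be a sufficiently large integer and $0\le\eta\le1$. If $V^2$ is partitioned into graphs $G_1,\ldots,G_r$ with degree functions $d_i$, then
$$\Phi:=\sum_i\Big[C(G_i)+\eta Q(G_i)+(\tfrac12+\eta)\int(d_i-1/r)^2\Big]\ge A(r)+\eta B(r).$$
\end{lemma}

We shall use a rescaled form. Suppose that $|P|=w$, that $0\le\eta w\le1$, and that $G_1,\ldots,G_r$ partition $P^2$. The sum $\sum_i(d_i-a)^2$ is smallest at $a=w/r$. So the lemma for $P$, with parameter $\eta w$, gives for every real $a$
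\begin{equation}\label{scaled}
\sum_i\big[C(G_i)+\eta Q(G_i)\big]\ge A(r)w^3+\eta B(r)w^4-(\tfrac12+\eta w)\int_P\sum_i(d_i-a)^2.
\end{equation}

\begin{proof}
Put $\e=1/r$. We use strong induction on the number of elements of $V$, for all $\eta$ at once. We first construct a line system.

Fix a color, and write $N(x)$ for neighborhoods in that color. A set $K$ is a \emph{core} if $\big||K|-\e\big|\le\beta\e$ and $|N(x)\sd K|\le\beta\e$ for all $x\in K$ outside a set of measure at most $\beta\e$. Take a maximal family of cores with pairwise intersections at most $\e/2$. Two cores with a larger intersection share a non-exceptional vertex. Hence every core is within $2\beta\e$ of a chosen one.

A chosen core $K$ defines the line $\ell=\{x:|N(x)\sd K|\le\delta\e/2\}$. These lines are disjoint. Counting edges between $\ell\setminus K$ and the non-exceptional vertices of $K$ gives $|\ell\sd K|=O(\beta\e)$. Let $G_\ell$ be the restriction of the color to $\ell$, with degree function $d'$. Its complement has maximum degree at most $\delta\e$ and measure $O(\beta\e^2)$. Do this for every color, and put
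$$\Phi_\ell=C(G_\ell)+\eta Q(G_\ell)+(\tfrac12+\eta)\int_\ell(d'-\e)^2.$$

Call $x$ \emph{free} in a color if it lies on no line of that color. Let $J$ be the sum, over the colors, of $\int_{\rm free}(d-\e)^2$ and the measure of the cherries not contained in a line of their color. Then
$$\Phi\ge\sum_\ell\Phi_\ell+J/2-3\sum_\ell\int_\ell|d'-\e|(d-d').$$
We claim that the last sum is $O(\delta J)$. For $z\notin\ell$ put $a=|N(z)\cap\ell|$, in the color of $\ell$. The contribution of $(z,\ell)$ is $O(\min(\delta\e a,\beta\e^2))$.

If $a\le2\e/3$, the cherries with end $z$ and both other vertices in $\ell$ have measure at least $\e a/4$. If $a>2\e/3$, then $z$ is free and $|N(z)\sd\ell|\ge\delta\e/3$. Either $|\ell\setminus N(z)|\ge\delta\e/10$, and those cherries have measure $\gtrsim\delta\e^2$, or $d(z)-\e\ge\delta\e/10$. If the last alternative occurs for $b$ lines of one color, then $d(z)\ge2b\e/3$, so $(d(z)-\e)^2\gtrsim b\delta^2\e^2$. This proves the claim.

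For a free $x$, the set $N(x)$ is not a core. Therefore
$$(d(x)-\e)^2+\int_{N(x)}|N(y)\sd N(x)|\,dy\ge\beta^2\e^2.$$
The integral counts cherries through $x$, so $|\E\dot r|=r-\E r(x)\lesssim J/(\beta\e)^2$. The pairs with an end that is free in their color have measure $O(\e|\E\dot r|+J/\e)$. The pairs joining two different lines of their color fall under the case $a\le2\e/3$, and have measure $O(J/\e)$. Hence $\gamma\lesssim J/(\beta^2\e)$.

Add each pair of $\bigcup\ell^2\setminus\bigcup G_\ell$ to $G_\ell$ for one line containing it. By (\ref{add}), this does not increase any $\Phi_\ell$. We now have a line system, to which we apply the affine parameters, and
\begin{equation}\label{phi1}
\Phi\ge\sum_\ell\Phi_\ell+\zeta\e(\gamma+\e|\E\dot r|).
\end{equation}

Apply Lemma \ref{expand} to each line. Every point is a proper subset of $V$, so by induction we may apply (\ref{scaled}) to it with $a=g_*$. To do so, add $r-r(x)$ empty colors, at a total cost of $O(g_*^2|\E\dot r|)$. With Lemma \ref{fisher}(i), we obtain
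$$\sum_\ell\Phi_\ell\ge\fl{\varphi+\pi(L)s}+\E\big[A(r)w^2+\eta B(r)w^3\big]-O(\sqrt\delta\,\e\Theta),$$
where $\pi(L)=L-(1+2\eta)(L-\e)-4\eta L^2$ and
$$\varphi=(L-w)f+\tfrac12(L-f-\e)^2-\tfrac12\dot g^2+\eta\big[(L-f-\e)^2+\chi-w\dot g^2\big].$$
By convexity, the expectation is at least $A(r)w_*^2+\eta B(r)w_*^3-O(\e^4|\E\dot w|)$.

Expand $\varphi$ about the starred values as a polynomial in $L,f,g$, with $w=f+g$. The constant term contributes $r\varphi_*+O(\e^3|\E\dot r|)$. The linear coefficients are $O(\e^2)$, $\e+O(\e^2)$ and $O(\e^2)$, and $\pi(L_*)=\e+O(\e^2)$. So Lemma \ref{fisher}(ii) applies. The remaining terms are
$$\tfrac12\dot L^2-\tfrac12\dot w^2+\eta(\dot L+\dot g-\dot w)^2+O(\eta\e)(\dot L^2+\dot w^2+\dot g^2)\ \ge\ \tfrac14\dot L^2-\dot w^2,$$
and $\fl{\dot w^2}\lesssim\sqrt\delta\,\e\Theta$. Together with (\ref{aff}) and (\ref{phi1}), this gives
$$\Phi\ge A(r)+\eta B(r)+\tfrac14\e\Theta-O(\delta^{1/4}\e\Theta)\ge A(r)+\eta B(r).\qedhere$$
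\end{proof}

\section{Proof of Theorem \ref{main}}

The construction has been checked. It remains to prove the inequality and to show that equality yields a plane. By (\ref{series}), $\tau$ is a strictly convex function of $q$ near $0$. Define $\e$ so that its slope at $q(k)$ is $-4+6\e$. Then $\e=q(k)+O(k^{-2})$, and over all large real $k'$ the function
$$\psi(k')=\tau(k')+(4-6\e)q(k')-1+3\e^2$$
has its unique minimum at $k'=k$. This minimum is $3\e^3+O(\e^4)$.

Let $H$ be a $3$-graph on a set $V$ of $n$ vertices, with the uniform measure, where $n$ is large in terms of $\e$. Let $U$ consist of the triples of distinct vertices that are not edges. Put $N(xy)=\{z:xyz\in U\}$ and $c(xy)=|N(xy)|$. For a quadruple, let $j$ count its triples in $U$, and call it \emph{bad} if $j\in\{2,3\}$. Define
$$\Psi=\int_{V^4}(j-1)_+-6\e|U|+3\e^2=3\int_{V^2}(c-\e)^2+\tfrac12|\{\text{bad quadruples}\}|.$$
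The two forms agree because $(j-1)_+=\frac12\binom j2+\frac12\mathbf 1_{\rm bad}$. By (\ref{jcount}), $\Psi$ is the tetrahedron density plus $(4-6\e)|U|-1+3\e^2+O(1/n)$. So it is enough to prove $\Psi\ge\psi(k)$ for an $H$ that minimizes
$$(\text{number of tetrahedra})-(1-3\e/2)\,n\cdot(\text{number of edges}),$$
since such an $H$ minimizes $\Psi$ up to $O(1/n)$. We may assume that $\Psi\le4\e^3$. Changing a single triple of $H$ shows that, for distinct $x,y,z$, the measure $b=|N(xy)\cup N(xz)\cup N(yz)|$ satisfies
\begin{equation}\label{flip}
b\le3\e/2\ \text{ if }xyz\in U,\qquad b\ge3\e/2-3/n\ \text{ if }xyz\notin U.
\end{equation}
In particular $c\le3\e/2$ everywhere.

Now call $K$ a \emph{core} if $\big||K|-\e\big|\le\beta\e$ and $|N(xy)\sd K|\le\beta\e$ for all pairs in $K^2$ outside a set of measure at most $\beta\e^2$. Two cores meeting in more than $\sqrt{2\beta}\,\e$ share a non-exceptional pair, so they are within $2\beta\e$ of each other. Take a maximal family of cores with pairwise intersections at most $\sqrt{2\beta}\,\e$. For each chosen $K$, define the line
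$$\ell=\big\{z:\ |\{x\in K:|N(xz)\sd K|>\delta\e/4\}|\le\delta\e/4\big\}.$$
Then $|K\setminus\ell|\le4\beta\e/\delta$. Each $z\in\ell$ lies in $N(xy)$ for non-exceptional pairs of measure at least $\e^2/2$, so $|\ell\setminus K|=O(\beta\e)$. The lines therefore have the following properties.
\begin{enumerate}
\item[(L1)] $|\ell|=\e+O(\sqrt\beta\,\e)$, and distinct lines meet in $O(\sqrt\beta\,\e)$. Outside a set of measure $O(\sqrt\beta\,\e^2)$, the pairs in $\ell^2$ satisfy $|N(xy)\sd\ell|=O(\sqrt\beta\,\e)$.
\item[(L2)] If $z\in\ell$, the $x\in\ell$ with $|N(xz)\sd\ell|>\delta\e$ have measure at most $\delta\e$.
\item[(L3)] If $z\notin\ell$, the $x\in\ell$ with $|N(xz)\sd\ell|\ge\delta\e/5$ have measure at least $\delta\e/5$.
\end{enumerate}

Put $\alpha=10^{-3}$. A pair $xy\in\ell^2$ is \emph{$\ell$-tight} if $|N(xy)\sd\ell|\le\alpha\e$. A pair that is tight for no line is \emph{loose}. By (\ref{flip}), a triple whose three pairs are $\ell$-tight lies in $U$, and no triple of $U$ has two pairs that are tight for different lines.

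Among the lines containing a pair $xy$, choose one maximizing $|N(xy)\cap\ell|$. If there is such a line and the maximum is at least $10\alpha\e$, this line \emph{owns} $xy$. Otherwise $xy$ is unowned. Every $\ell$-tight pair is owned by $\ell$. Let $G_\ell$ be the graph of pairs owned by $\ell$. By (L2), its complement in $\ell^2$ has maximum degree at most $\delta\e$. Let $c'(xy)$ be the measure of the common neighborhood in $G_\ell$, and put
\begin{align*}
\Psi_\ell&=3Q(G_\ell)-6\e T(G_\ell)+3\e^2|G_\ell|\\
&=3\int_{G_\ell}(c'-\e)^2+3\,|\{(x,y,z,t)\in\ell^4:\text{only the pair $zt$ is not in }G_\ell\}|.
\end{align*}
Note that $c'=\e+O(\delta\e)$, and that $\int_{G_\ell}|c'-\e|=O(\sqrt\beta\,\e^3)$ by (L1).

A bad quadruple is \emph{regular} if five of its pairs are tight for the same line. Let
$$J=3\int_{\rm loose}(c-\e)^2+\tfrac12|\{\text{irregular bad quadruples}\}|.$$
The next three claims charge all errors to $J$. For a pair $zt$, let $b_i$ be the measure of the $(x,y)\in N(zt)^2$ for which $(x,y,z,t)$ has $j=i$. Put
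$$\cost(zt)=3(c(zt)-\e)^2+3b_2+b_3.$$
A quadruple with $j=2$ is counted here at one of its six pairs, and one with $j=3$ at three. In a regular bad quadruple, these pairs are tight. Hence $\int_{\rm loose}\cost\le J$.

For $z\notin\ell$, let $a(z,\ell)$ be the measure of the $\ell$-tight pairs $xy$ with $xyz\in U$. Call $z$ a \emph{satellite} of $\ell$ if $a(z,\ell)>\e^2/2$.

\medskip
{\bf Claim 1.} The sum over all lines of the measure of their satellites is $O(J/(\delta\e)^3)$, and
$$\sum_\ell\int_{z\notin\ell}\min\big(\delta\e\,a(z,\ell),\sqrt\beta\,\e^3\big)\lesssim\delta J.$$

Proof of Claim. Fix $z\notin\ell$, and let $W$ be the graph of pairs counted by $a=a(z,\ell)$. Consider triangles $(x,y,t)$ of $\ell$-tight pairs that have $xy\in W$ but are not triangles of $W$. Each forms an irregular bad quadruple with $z$, and determines $\ell$. Cauchy--Schwarz gives $T(W)\le a^{3/2}$, so their measure is at least
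$$a(L-\sqrt a)-O\big(\min(\delta\e a,\sqrt\beta\,\e^3)\big).$$
This is $\gtrsim\e a$ if $z$ is not a satellite. It is $\gtrsim\delta^3\e^3$ if $z$ is a satellite with $L^2-a\ge\delta^3\e^2$.

In the remaining case, $|\ell\setminus N(xz)|\le\delta\e/20$ for all $x\in\ell$ outside a set of measure $20\delta^2\e$. By (L3), a measure at least $\delta\e/6$ of these $x$ have $c(xz)\ge L+\delta\e/10$. Such pairs $xz$ are loose, since $z\notin\ell$. Each arises for only one $\ell$, since $c\le3\e/2$. So $(z,\ell)$ again accounts for $\gtrsim\delta^3\e^3$ in $J$. Both assertions follow, as $\beta\ll\delta$. \qed

\medskip
{\bf Claim 2.} $\Psi\ge\sum_\ell\Psi_\ell+J/4$.

Proof of Claim. We first show that the loose owned pairs have measure $O(J/\e^2)$. Let $zt$ be loose and owned by $\ell$, and write $N=N(zt)$. If $|c(zt)-\e|<\alpha\e/4$, then $|N\setminus\ell|\ge\alpha\e/3$. In that case (L2) gives $b_2+b_3\ge(10\alpha-\delta)(\alpha/3-\delta)\e^2$. Either way, $\cost(zt)\gtrsim\e^2$.

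For an unowned pair $zt$, let $\rho(zt)$ be the measure of the $x\in N(zt)$ such that $xz$ or $xt$ is tight for a line containing both $z$ and $t$. For such an $x$, the corresponding neighborhood $N(xz)$ or $N(xt)$ meets $N(zt)$ in at most $11\alpha\e$. Therefore
\begin{equation}\label{rho}
\cost(zt)\ge3(c-\e)^2+\rho\,(c-11\alpha\e)_+\ge\e\rho/2.
\end{equation}
For the last step, use the second term if $c\ge0.52\e$. Otherwise use the first term and $\rho\le c$.

Now compare $\sum\Psi_\ell$ with
$$\Psi-J=3\int_{\rm tight}(c-\e)^2+\tfrac12|\{\text{regular bad quadruples}\}|.$$
We begin with the squares. Loose owned pairs contribute $O(\delta^2J)$. At an $\ell$-tight pair $xy$, we have $(c'-\e)^2-(c-\e)^2\le2|c'-\e||c-c'|$. Consider a vertex $z$ counted by exactly one of $c(xy)$ and $c'(xy)$. There are three possibilities.
\begin{itemize}
\item $z\notin\ell$. These vertices contribute $O(\delta J)$ in total, by Claim 1.
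\item $z\in\ell$ and one of $xz,yz$ is loose and owned. Given that pair, the third vertex ranges over measure $O(\e)$. The total is again $O(\delta J)$.
\item $z\in\ell$, $xyz\in U$, and one of $xz,yz$ is unowned. The third vertex is counted by $\rho$ at that pair, so (\ref{rho}) gives a total of $O(\delta J)$.
\end{itemize}

Next consider the quadruples counted in $\Psi_\ell$. Those in which one of the five pairs of $G_\ell$ is loose contribute $O(\delta\e^2)$ per loose owned pair, hence $O(\delta J)$. Any other such quadruple is bad and regular, unless both $x$ and $y$ lie in
$$X_\ell(zt)=\{x\in N(zt):xz\text{ and }xt\text{ are $\ell$-tight}\}.$$
The weights $3$ and $\frac12$ agree, as the exceptional pair has six possible positions. So the remaining loss at $zt$ is $3\sum|X_\ell(zt)|^2$, summed over the lines that do not own $zt$. It vanishes if $zt$ is tight. If $zt$ is unowned, it is at most $30\alpha\e\rho\le\cost(zt)/10$.

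Suppose that $zt$ is loose and owned by $\ell_0$. Put $a=|N(zt)\cap\ell_0|\ge10\alpha\e$, and let $X$ be the union of the disjoint sets $X_\ell(zt)$ with $\ell\ne\ell_0$. By the choice of $\ell_0$, the loss is at most $3a|X|$. By (L2), $|X\cap\ell_0|\le\delta\e$. So for each $x\in X$, the set
$$(N(zt)\cap\ell_0)\setminus(X\cup N(xz)\cup N(xt))$$
has measure at least $a-2.5\alpha\e\ge3a/4$. Every $y$ in this set gives a quadruple with $j=2$. Counting both $(x,y)$ and $(y,x)$, we get $b_2\ge3a|X|/2$. The loss is thus at most $\frac23\cost(zt)$.

Altogether, $\sum\Psi_\ell\le\Psi-J+(\frac23+O(\delta))J$. \qed

\medskip
{\bf Claim 3.} The unowned pairs have measure $O(J/(\beta^5\e^2))$.

Proof of Claim. Put $\xi=\beta^5$. We need only consider unowned pairs $zt$ with $\cost(zt)\le\xi\e^2$. Then $N=N(zt)$ has measure within $\sqrt\xi\,\e$ of $\e$. Moreover $xyz,xyt\in U$ for all pairs in $N^2$ outside a set of measure $\xi\e^2$.

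Suppose that $|N\cap\ell|\ge0.9\e$ for some line $\ell$. Then each of $z,t$ is a member or a satellite of $\ell$. They are not both members, as $zt$ is unowned. The satellites of one line have measure $O(\e)$, since $c\le3\e/2$. By Claim 1, these pairs have measure $O(J/(\delta^3\e^2))$.

Suppose that there is no such line. Then $N$ is not a core, and every pair whose neighborhood misses at most $\alpha\e$ of $N$ is loose. Let
\begin{align*}
X&=\{x\in N:|N\setminus N(xz)|\le\sqrt\xi\,\e\},\\
W&=\{(x,y)\in N^2:xyz\in U,\ |N\setminus N(xy)|\le\xi^{1/4}\e\}.
\end{align*}
We assert that
\begin{equation}\label{twostep}
\e^{-1}\int_X\cost(xz)\,dx+\e^{-2}\int_W\cost(xy)\,dx\,dy\ge\xi\e^2.
\end{equation}
Suppose not. Since $|N\setminus X|\le\sqrt\xi\,\e$, the first integral shows that $|N^3\setminus U|=O(\sqrt\xi\,\e^3)$. Hence $|N^2\setminus W|=O(\xi^{1/4}\e^2)$. The second integral shows that $|c-\e|\le\xi^{1/4}\e$ on $W$, outside a set of measure $\sqrt\xi\,\e^2$. As $\xi^{1/4}\ll\beta$, this makes $N$ a core, a contradiction.

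Integrate (\ref{twostep}) over the pairs $zt$ under consideration. Only costs of loose pairs occur. Given $xz$, the vertex $t$ lies in $N(xz)$, and given $xy$, the vertex $z$ lies in $N(xy)$. So the left side integrates to $O(J)$. \qed

\medskip
Give each unowned pair that lies in a line to one such line. By (\ref{add}), adding pairs of measure $a$ changes $\Psi_\ell$ by $-(3+O(\delta))\e^2a$. We now have a line system, and Claims 2 and 3 give
\begin{equation}\label{reduced}
\Psi\ge\sum_\ell\Psi_\ell+\zeta\e^2\gamma.
\end{equation}

By (\ref{ie}), $\sum\Psi_\ell=3\sum L^2(L-\e)^2+(3+O(\delta))\e^2h$. As $\Psi\le4\e^3$, we get $h\lesssim\e$, $\gamma\lesssim\e/\zeta$ and $\sum L^2(L-\e)^2\lesssim\e^3$. From now on, let $r=\E r(x)=\sum L$ and $k'=r-1$. There are $O(\e^{-2})$ lines, so
$$\e r=1+h-\gamma-\sum_\ell L(L-\e)=1+O(\sqrt\e).$$
We use the projective parameters belonging to $k'$. Then $\E\dot r=0$ and $L_*=\e+O(\e^{3/2})$.

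\medskip
{\bf Claim 4.} $\Psi-\psi(k')\gtrsim\e^2\Theta$.

Proof of Claim. We have $\Psi_\ell/(6\e)=C(G_\ell)+Q(G_\ell)/(2\e)+\int_\ell(\e d/2-d^2)$, where $d=L-f-s$. Lemmas \ref{expand} and \ref{fisher}(i) give
\begin{equation}\label{top}
\frac1{6\e}\sum_\ell\Psi_\ell\ge\fl{\varphi+\pi(L)s}+\sum_P\sum_{\ell\supseteq P}\Big[C(G_\ell[P])+\frac{Q(G_\ell[P])}{2\e}\Big]-O(\sqrt\delta\,\e\Theta),
\end{equation}
where now
$$\varphi=\frac{\chi}{2\e}+(L-w)f+\frac\e2(L-f)-(L-f)^2,\qquad \pi(L)=3L-\frac{2L^2}\e-\frac\e2.$$
Put $\Gamma=\fl{\dot g^2}/\e$.

Consider the point $P$ of a vertex $x$. Its measure satisfies $w\le2\delta\e$, and $P^2$ is partitioned into $r(x)\ge r/2$ graphs. Apply (\ref{scaled}) with $\eta=1/(2\e)$ and $a=g_*$. The inner sum in (\ref{top}) is at least $w\,\omega(r(x),w)$, where
$$\omega(r,w)=A(r)w^2+B(r)w^3/(2\e),$$
less a loss of at most $(\frac12+\delta)\int_P\sum_\ell\dot g^2$. The inner sum is nonnegative, so the loss is also at most $w\,\omega=O(\e^2w^3)$. Since $\E w^2\lesssim\e^4+\e^2\Theta$, the total loss over all points is at most
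\begin{equation}\label{loss}
\tfrac12\e\min(\Gamma,C_0\e^5)+O(\delta\e(\Gamma+\Theta))
\end{equation}
for an absolute constant $C_0$.

The $i$th derivatives of $A$ and $B$ are $O(\e^{2+i})$ on $[r/2,2r]$, for $i\le2$. Using convexity in $w$ and then Taylor's theorem in $r$, we find constants $e_1=O(\e^7)$ and $e_2=O(\e^4)$ with
$$\omega(r(x),w(x))\ge\omega(r,w_*)+e_1\dot r+e_2\dot w-O(\e^8\dot r^2+\e^2\dot w^2).$$
This also holds for thin $x$, with $0$ on the left, because then $\e^8\dot r^2\gtrsim\e^6$. By Lemma \ref{fisher}(i), $\sum_Pw\,\omega\ge\omega(r,w_*)-O(\e^4\Theta)$.

Expand $\varphi$ in $L,f,g$ about the starred values. By (\ref{proj}), $r\varphi_*+\omega(r,w_*)=\psi(k')/(6\e)$. The linear coefficients are $O(\e^{3/2})$, $\pi(L_*)+O(\e^2)$ and $O(\e^2)$, and $\pi(L_*)=\e/2+O(\e^{3/2})$. So Lemma \ref{fisher}(ii) applies. Throughout the relevant range, the second derivatives of $\varphi$ are within $O(\delta)$ of their values at $(L,f,g)=(\e,0,0)$. Hence the remaining terms are
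$$\tfrac12(\dot L+\dot g)^2+\tfrac12\dot g^2-\dot w(\dot L+\dot g)+O(\delta)(\dot L^2+\dot g^2+\dot w^2).$$
Recall that $\fl{\dot w^2}\lesssim\sqrt\delta\,\e\Theta$. Combining these estimates with (\ref{reduced}), (\ref{top}) and (\ref{loss}), we obtain
$$\frac{\Psi-\psi(k')}{6\e}\ge\frac{\e R}6-O\big(\delta^{1/4}\e(\Theta+\Gamma)\big),$$
where
$$R=|h-h_*|+\zeta\gamma+\fl{(\dot L+\dot g)^2}/\e+(\Gamma-C_0\e^5)_+.$$

It remains to see that $\Theta+\Gamma\lesssim R$. By the triangle inequality, $\Gamma\lesssim R+S$ and $S\lesssim R+\Gamma\lesssim R+\e^5$. If $R\ge\e^5$, we are done. Otherwise $\Theta=O(\e^5)$, and Lemma \ref{fisher}(iii) gives $S\lesssim R$. \qed

\medskip
Claim 4 shows that $\Psi\ge\psi(k')\ge\psi(k)$, which proves that $F(1-q(k))\ge\tau(k)$.

Finally, suppose that equality holds. Then $\Psi\to\psi(k)$ for the minimizers $H$ along some sequence $n\to\infty$. By Claim 4 and strict convexity, $k'\to k$ and $\Theta\to0$. By Lemma \ref{fisher}(i), each of $\E\dot r^2$, $\E\dot w^2$, $\fl s$, $\gamma$ and $S$ tends to $0$.

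Since $r(x)$ is an integer, so is $k$. Apart from a set of measure $o(1)$, the space $V$ consists of $v=k^2+k+1$ points, each of measure $1/v+o(1)$. For large $n$, any two of them lie on a common line because $\gamma\to0$, and on only one because $\fl s\to0$. Every line has measure $(k+1)/v+o(1)$, so it contains exactly $k+1$ of these points. The points and lines therefore form a projective plane of order $k$. \qed

\end{document}
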